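# Critical functions and the Yamabe invariant of $S^2\times S^2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yamabe invariant of $S^2\times S^2$ is larger than $56.3$, and therefore larger than that of $\mathbb{CP}^2$. We also prove, for surgeries of dimension one and two, the conjecture of Ammann, Dahl and Humbert on the constant in their surgery formula. New lower bounds in dimensions four and five follow, as well as new exact values in dimension four. The method is a comparison of potentials, resembling that in the theory of critical functions.

## 1. Introduction

We are concerned with the following question.

**Problem.** *Is the Yamabe invariant of $S^2\times S^2$ at least as large as that of $\mathbb{CP}^2$?*

Let $(X,g)$ be a Riemannian manifold of dimension $n\ge3$, with scalar curvature $S_g$. We write $\Delta=\nabla^i\nabla_i$, $2^*=\frac{2n}{n-2}$ and $a_n=\frac{4(n-1)}{n-2}$. For a function $h$ on $X$, set
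$$I_{h,g}(u)=\int_X\big(|\nabla u|^2+hu^2\big)\,dv_g,\qquad \lambda_{h,g}=\inf_u\frac{I_{h,g}(u)}{\|u\|_{2^*}^2},$$
the infimum being taken over nonzero $H^1$ functions with compact support. The Yamabe constant is the conformal invariant $Y(X,g)=a_n\lambda_{S_g/a_n,\,g}$. The Yamabe invariant of a closed manifold $M$ is $\sigma(M)=\sup_gY(M,g)$. All spheres carry the metric of curvature $1$.

In dimension four one has
$$\sigma(S^4)=8\sqrt6\,\pi\approx61.56,\qquad \sigma(\mathbb{CP}^2)=12\sqrt2\,\pi\approx53.31,$$
the second value being due to LeBrun [L1]. The Einstein metric of $S^2\times S^2$ has Yamabe constant $16\pi\approx50.27$. Böhm, Wang and Ziller [BWZ] showed that $\sigma(S^2\times S^2)>16\pi$, and we know of no better lower bound. The problem above is discussed by LeBrun in [L2]. A positive answer would follow if the product metric whose factors have curvatures $1$ and $2$ were a Yamabe minimizer.

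We go instead through noncompact model spaces, which enter by two known theorems.

**Theorem (Akutagawa, Florit, Petean [AFP]).** *If $(N^m,g_N)$ is closed and $l\ge2$, then $Y(N\times S^l,\,tg_N+g_{S^l})\to Y(\mathbb R^m\times S^l)$ as $t\to\infty$.*

Let $\mathbb H^m_c$ be the simply connected space of curvature $-c^2$. For $1\le k\le n-3$, set
$$\mathbb M^{n,k}_c=\mathbb H_c^{k+1}\times S^{n-k-1},\qquad \Lambda_{n,k}=\inf_{0\le c\le1}Y(\mathbb M_c^{n,k}).$$

**Theorem (Ammann, Dahl, Humbert [ADH1, ADH2]).** *Suppose that $k\le n-4$, or that $k=n-3$ and $n\in\{4,5\}$. If $N$ is obtained from the closed manifold $M^n$ by surgery on a $k$-sphere, then $\sigma(N)\ge\min\{\sigma(M),\Lambda_{n,k}\}$.*

These authors conjectured that the infimum defining $\Lambda_{n,k}$ is attained at $c=0$; see [HP] for numerical evidence. They proved $\Lambda_{4,1}\ge38.9$ and $\Lambda_{5,2}\ge45.1$ in [ADH3]. Isoperimetric comparison gives $Y(\mathbb R^2\times S^2)\ge0.68\,Y(S^4)$ (Petean and Ruiz [PR]). This was raised to about $0.78\,Y(S^4)$ in [RV], which is still below $16\pi$. In the other direction, $Y(\mathbb R^2\times S^2)$ is at most about $59.4$ [AFP].

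For upper bounds on $\sigma$ we shall use the following result.

**Theorem (Gursky, LeBrun [GL]).** *Let $M$ be a closed oriented four-manifold with positive definite intersection form. If $M$ has a spin$^c$ structure with $c_1^2>b_2(M)$, then $\sigma(M)\le4\pi\sqrt{2c_1^2}$.*

In particular $\sigma(\mathbb{CP}^2\#\mathbb{CP}^2)\le8\sqrt5\,\pi<56.2$.

Our terminology is that of critical functions, introduced by Hebey and Vaugon [HV] and developed by Collion [C]. Let $K$ be the sharp Euclidean Sobolev constant, so that $Y(S^n)=a_nK^{-2}$. By Aubin [A], one always has $\lambda_{h,g}\le K^{-2}$. The function $h$ is *subcritical* if this inequality is strict, and *weakly critical* otherwise. Three features of our argument have parallels in [C].

- The potential $h$ is a free variable, and a subcritical potential has a minimizer. A lower bound on $\lambda_{h,g}$ can therefore be proved by excluding minimizers.
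- The number $\lambda_{h,g}$ is monotone in $h$, and potentials transform conformally like scalar curvature. One may therefore choose the conformal metric to suit the potential.
- Subcritical data are studied along a path joining them to weakly critical data.

We shall not need the blow-up analysis of [C].

## 2. Statement of the results

Our first theorem answers the problem.

**Theorem 1.** *One has*
$$Y(\mathbb R^2\times S^2)\ \ge\ \frac{84\pi}{5}\sqrt{\frac{6065}{5324}}\ >\ 56.3,\qquad Y(\mathbb R^3\times S^2)>69.5 .$$
*Consequently $\sigma(\Sigma\times S^2)>56.3$ for every closed surface $\Sigma$. In particular,*
$$\sigma(S^2\times S^2)>\sigma(\mathbb{CP}^2).$$

The first bound is more than $0.91\,Y(S^4)$. To use it in the surgery formula, we need to control all the spaces $\mathbb M_c^{n,k}$.

**Theorem 2.** *Let $k\in\{1,2\}$ and $n\ge k+3$. Then $c\mapsto Y(\mathbb M_c^{n,k})$ is nondecreasing on $[0,1]$. Hence*
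$$\Lambda_{n,k}=Y(\mathbb R^{k+1}\times S^{n-k-1}).$$

Thus $\Lambda_{4,1}>56.3$ and $\Lambda_{5,2}>69.5$. The remaining theorems follow from these two bounds.

**Theorem 3.** *If $N$ is obtained from a closed four-manifold $M$ by surgeries on circles, then $\sigma(N)\ge\min\{\sigma(M),56.3\}$. In particular,*
$$\sigma(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)\ \ge\ 56.3\ >\ \sigma(\mathbb{CP}^2\#\mathbb{CP}^2).$$
*Moreover, every finitely presented group is the fundamental group of a closed four-manifold with $\sigma\ge56.3$.*

Since $\Lambda_{4,1}$ now exceeds $\sigma(\mathbb{CP}^2)$, the surgery formula also gives exact values.

**Theorem 4.** *Let $Z$ be obtained from a connected sum of copies of $S^1\times S^3$ by surgeries on circles, and suppose that $b_2(Z)=0$. Then*
$$\sigma(\mathbb{CP}^2\#Z)=12\sqrt2\,\pi .$$
*Every group with finite abelianization and a finite presentation with as many relations as generators is the fundamental group of such a manifold.*

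**Theorem 5.** *Every closed simply connected spin five-manifold satisfies $\sigma>69.5$.*

For comparison, $\sigma(S^5)\approx79.0$, and the bound in [ADH3] is $45.1$.

## 3. Three tools

From now on $m,l\ge2$ and $n=m+l$. On $\mathbb H^m_c\times S^l$, we denote by $r$ the distance to a fixed origin in the first factor. A function is *radial* if it depends only on $r$ and on the point $\theta\in S^l$. No symmetry in $\theta$ is assumed.

### 3.1. Symmetrization

**Proposition 1.** *The Yamabe constant of $\mathbb H_c^m\times S^l$ can be computed using radial functions only.*

*Proof.* This is standard, and we recall why. Given a smooth $u$ with compact support, let $u^*(\cdot,\theta)$ be the symmetric decreasing rearrangement of $|u(\cdot,\theta)|$ in $\mathbb H^m_c$. All $L^p$ norms are preserved. By the Pólya–Szegő inequality [Ba], the part of the Dirichlet integral tangent to $\mathbb H^m_c$ does not increase.

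Rearrangement is a contraction in $L^2$ and commutes with rotations of $S^l$. Taking difference quotients, we get $\|Xu^*\|_2\le\|Xu\|_2$ for each standard rotation field $X$ of $S^l$. Summing the squares shows that the part tangent to $S^l$ does not increase either. The scalar curvature is constant, so the result follows. ∎

### 3.2. The subcritical alternative

Let $N=\{r\le T\}\subset\mathbb R^m\times S^l$, with a metric
$$g=e^{-2\psi(r)}\big(dr^2+J(r)^2g_{S^{m-1}}+g_{S^l}\big).\tag{1}$$
Here $\psi(r)$ is smooth on the closed ball of $\mathbb R^m$, and $J$ is smooth and positive on $(0,T]$, with $J=r$ near $0$. For a constant $h>0$, let $\lambda_h^{\rm rad}$ be the infimum of $I_{h,g}(u)/\|u\|^2_{2^*}$ over the nonzero radial functions in $H^1(N)$. No boundary condition is imposed.

**Proposition 2.** *If $\lambda=\lambda_h^{\rm rad}<K^{-2}$, the infimum is attained by a smooth positive radial function $u$ satisfying*
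$$-\Delta u+hu=\lambda u^{2^*-1}\ \text{ in }N,\qquad\partial_\nu u=0\ \text{ on }\partial N.\tag{2}$$

*Proof.* Let $u_i\ge0$ be a minimizing sequence with $\|u_i\|_{2^*}=1$ and $u_i\rightharpoonup u$ in $H^1$. Set $z_i=u_i-u$.

On $\{r\ge T/2\}$, radial functions depend on $l+1<n$ variables, so there $z_i\to0$ in $L^{2^*}$. We cut off $z_i$ near $\partial N$ and apply Aubin's Sobolev inequality with first constant $K^2+\varepsilon$, for arbitrary $\varepsilon>0$ [A]. This gives
$$\|z_i\|_{2^*}^2\le K^2\|\nabla z_i\|_2^2+o(1).$$
Therefore
$$\lambda=I_{h,g}(u)+\|\nabla z_i\|_2^2+o(1)\ge\lambda\|u\|_{2^*}^2+K^{-2}\|z_i\|_{2^*}^2+o(1).$$
By the Brezis–Lieb lemma, $\|u\|_{2^*}^{2^*}+\|z_i\|_{2^*}^{2^*}\to1$, and so $\|u\|_{2^*}^2+\|z_i\|_{2^*}^2\ge1-o(1)$. Since $0\le\lambda<K^{-2}$, we obtain $z_i\to0$ in $L^{2^*}$. Thus $u$ is a minimizer.

Averaging test functions over $O(m)$ shows that $u$ is a weak solution of (2). Weak solutions of this critical Neumann problem are smooth up to the boundary [Ch]. The strong maximum principle and Hopf's lemma give $u>0$. ∎

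### 3.3. Obata's identity for radial functions

The Ricci tensor of (1) is diagonal with respect to the splitting into $\partial_r$, $TS^{m-1}$ and $TS^l$. Set $j=J'/J$. The conformal change formula gives the eigenvalue $A$ in the direction $\partial_r$ and the eigenvalue $B$ on $TS^l$:
$$\begin{aligned}
A&=e^{2\psi}\big[(n-1)\psi''+(m-1)(j\psi'-j'-j^2)\big],\\
B&=e^{2\psi}\big[\,l-1+\psi''+(m-1)j\psi'-(n-2)\psi'^2\big].
\end{aligned}\tag{3}$$
The gradient of a radial function has no component along $S^{m-1}$. For this reason the third eigenvalue will play no role.

**Proposition 3.** *Suppose that $A\ge\rho$ and $B\ge\rho$ on $N$, where $\rho>0$, and that $\psi'(T)=0$. Then for $0<h<n\rho/a_n$,*
$$\lambda_h^{\rm rad}\ge\min\big\{h\operatorname{Vol}(N,g)^{2/n},\,K^{-2}\big\}.$$

*Proof.* We may assume that $\lambda=\lambda_h^{\rm rad}<K^{-2}$. Let $u$ be the minimizer of Proposition 2. It suffices to show that $u$ is constant, since the quotient of a constant is $h\operatorname{Vol}(N,g)^{2/n}$.

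Set $\rho'=a_nh/n<\rho$ and $v=u^{-2/(n-2)}$. Equation (2) becomes
$$v\Delta v=\frac n2|\nabla v|^2-\frac{n\rho'}{2(n-1)}v^2+\frac{2\lambda}{n-2},\qquad\partial_\nu v=0.$$
Define
$$H=\nabla^2v-\frac{\Delta v}{n}\,g,\qquad P=\Delta v+\frac{n\rho'}{n-1}\,v .$$
Then
$$vP=\frac n2|\nabla v|^2+\frac{n\rho'}{2(n-1)}v^2+\frac{2\lambda}{n-2},$$
and differentiating gives $v\nabla P=nH(\nabla v)$. Commuting derivatives, we find
$$\operatorname{div}H=\frac{n-1}{n}\nabla\Delta v+\operatorname{Ric}(\nabla v)=(n-1)\frac{H(\nabla v)}{v}+(\operatorname{Ric}-\rho'g)(\nabla v).$$
Hence
$$\operatorname{div}\big(v^{1-n}H(\nabla v)\big)=v^{1-n}\Big(|H|^2+(\operatorname{Ric}-\rho'g)(\nabla v,\nabla v)\Big)\ge(\rho-\rho')\,v^{1-n}|\nabla v|^2.\tag{4}$$
The inequality holds because $v$ is radial.

On $\partial N$, the vector $\nabla v$ is tangent to $S^l$. By the Neumann condition, $H(\nabla v,\nu)$ equals, up to sign, the second fundamental form of $\partial N$ evaluated on $(\nabla v,\nabla v)$. On $TS^l$ this form is proportional to $\psi'(T)=0$. Integrating (4) over $N$ therefore gives $\nabla v=0$. ∎

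Identity (4) goes back to Obata [O]. Under a full Ricci bound on a closed manifold, the resulting Sobolev inequality is due to Ilias [I]; see also Bidaut-Véron and Véron [BV]. Requiring curvature bounds only in the directions along which the functions vary is in the spirit of the curvature-dimension condition of Bakry and Émery [BE]. Conformal changes were combined with that condition in [DGS], for the Caffarelli–Kohn–Nirenberg inequalities.

### 3.4. Principle of the proof of Theorem 1

We look for a metric $\hat g=e^{-2\psi(r)}g_0$, conformal to the product metric $g_0$ of $\mathbb R^m\times S^l$, with the following properties. The eigenvalues $A$ and $B$ are at least $\rho$, the Yamabe potential $S_{\hat g}/a_n$ dominates the constant potential $n\rho/a_n$, and the volume is large.

Proposition 3 handles the constant potential. Monotonicity in $h$ and conformal invariance then bound $Y(\mathbb R^m\times S^l)$ from below.

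For the metrics that we use, the Ricci curvature along $S^{m-1}$ tends to $-\infty$ as $r\to\infty$, so Ilias's theorem does not apply to them. It is the restriction to radial functions that makes the comparison possible.

## 4. Proof of Theorem 1

### 4.1. The comparison

Let $\hat g=e^{-2\psi(r)}g_0$, and let $\Delta_0\psi=\psi''+\frac{m-1}{r}\psi'$. Taking $J=r$ in (3), and recalling the conformal change formula for scalar curvature, we have
$$\begin{aligned}
A&=e^{2\psi}\Big[(n-1)\psi''+\tfrac{m-1}{r}\psi'\Big],\\
B&=e^{2\psi}\big[\,l-1+\Delta_0\psi-(n-2)\psi'^2\big],\\
S_{\hat g}&=e^{2\psi}\big[\,l(l-1)+2(n-1)\Delta_0\psi-(n-1)(n-2)\psi'^2\big].
\end{aligned}\tag{5}$$

**Proposition 4.** *Let $\psi(r)$ be smooth on $\mathbb R^m$, with $\psi'>0$ for $r>0$. Suppose that $\psi\to\infty$ and $\psi',\psi''\to0$ as $r\to\infty$. Suppose also that, for some $\rho>0$,*
$$A\ge\rho,\qquad B\ge\rho,\qquad S_{\hat g}\ge n\rho .\tag{6}$$
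*If $V$ denotes the volume of $\hat g$, then*
$$Y(\mathbb R^m\times S^l)\ge\min\{n\rho V^{2/n},\,Y(S^n)\}.$$

*Proof.* **First step: closing off the end.** We modify $\hat g$ far out so as to obtain a boundary at which Proposition 3 applies. For $R$ large, let
$$\gamma(r)=e^{-1/(r-R)}\ \text{ for }r>R,\qquad \gamma(r)=0\ \text{ for }r\le R.$$
On $[R,R+\frac14]$ one has $0\le\gamma\le\gamma'\le\gamma''$. Set
$$\tilde\psi=\psi-\gamma,\qquad\tilde J=re^{-n\gamma}.$$

We have $\psi'(R)>0$ and $\psi'\to0$ at infinity, whereas $\gamma'(R+s)$ is positive and independent of $R$ for each $s>0$. Thus $\tilde\psi'$ has a first zero $T>R$, and $T-R\to0$ as $R\to\infty$.

Let $\tilde g$ be the metric (1) on $N_R=\{r\le T\}$ defined by $\tilde\psi$ and $\tilde J$, with eigenvalues $\tilde A$ and $\tilde B$. It agrees with $\hat g$ on $\{r\le R\}$. On $[R,T]$, the quantities $1/r$, $\psi'$, $\psi''$, $\gamma$, $\gamma'$, $\gamma''$ and $e^{-2\psi}$ all tend uniformly to $0$ as $R\to\infty$.

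By (3), on this interval
$$\tilde B=e^{2\tilde\psi}\big(l-1+o(1)\big)\ge\rho$$
for $R$ large. Substituting $\tilde j=1/r-n\gamma'$ in (3) gives
$$e^{-2\tilde\psi}\tilde A-e^{-2\psi}A=\big[(m-1)n-(n-1)\big]\gamma''+(m-1)\gamma'\Big[\frac{2n-1}{r}-n\psi'-n(n-1)\gamma'\Big].$$
The first bracket is at least $1$, the second is $o(1)$, and $\gamma'\le\gamma''$. So the right-hand side is at least $\gamma''/2$ for $R$ large. On the other hand,
$$\rho e^{-2\tilde\psi}\le\rho e^{-2\psi}(1+4\gamma)\le\rho e^{-2\psi}+\gamma''/2\le e^{-2\psi}A+\gamma''/2 .$$
Hence $\tilde A\ge\rho$. Thus $(N_R,\tilde g)$ satisfies the hypotheses of Proposition 3, and its volume $V_R$ satisfies $\liminf_{R\to\infty}V_R\ge V$.

**Second step: comparing the potentials.** Let $u$ be a radial $H^1$ function with compact support, and let $0<h<n\rho/a_n$. For $R$ large, the support of $u$ lies in $\{r<R\}$, where $\tilde g=\hat g$. By (6) and Proposition 3,
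$$I_{S_{\hat g}/a_n,\,\hat g}(u)\ge I_{h,\tilde g}(u)\ge\min\{hV_R^{2/n},K^{-2}\}\,\|u\|^2_{L^{2^*}(\hat g)}.$$
Let $R\to\infty$ and then $h\to n\rho/a_n$. The conformal factor is radial, so conformal invariance gives the same lower bound for the quotient of radial functions in the metric $g_0$. We multiply by $a_n$ and conclude by Proposition 1. ∎

### 4.2. Dimension four

Let $m=l=2$, and take
$$w=\Big(1+\frac38r^2\Big)^{1/3},\qquad x=w-1,\qquad\psi=\frac{11}{5}\,x,\qquad\rho=\frac{21}{10}.$$
Since $r^2=\frac83(w^3-1)$, we get
$$\psi'=\frac{11}{20}\,rw^{-2},\qquad\psi''=\frac{11}{15}w^{-5}-\frac{11}{60}w^{-2},$$
$$\Delta_0\psi=\frac{11}{15}w^{-5}+\frac{11}{30}w^{-2},\qquad\psi'^2=\frac{121}{150}\big(w^{-1}-w^{-4}\big).$$
The hypotheses of Proposition 4 at infinity hold. Set $\Theta=e^{22x/5}(1+x)^{-5}$. Then (5) reads
$$A=\frac{11}5\,\Theta,\qquad B=\Theta\,p(x),\qquad S_{\hat g}=\Theta\,q(x),$$
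where
$$\begin{aligned}
p&=w^5+\tfrac{11}{30}w^3+\tfrac{11}{15}-\tfrac{121}{75}(w^4-w)=2.1+1.26x+1.42x^2+\tfrac{587}{150}x^3+\tfrac{254}{75}x^4+x^5,\\
q&=2w^5+\tfrac{11}{5}w^3+\tfrac{22}{5}-\tfrac{121}{25}(w^4-w)=8.6+2.08x-2.44x^2+2.84x^3+5.16x^4+2x^5.
\end{aligned}$$
The decimal coefficients are exact. We check (6) on two ranges.

*The range $0\le x\le0.3$.* Here $\log(1+x)\le x-\frac{x^2}2+\frac{x^3}3\le x-0.4x^2$. Hence
$$\log\Theta\ge-0.6x+2x^2,\qquad\Theta\ge1-0.6x+2x^2\ge0.955.\tag{7}$$
It follows that $A\ge2.101>\rho$, and that
$$B\ge(1-0.6x+2x^2)(2.1+1.26x)=2.1+3.444x^2+2.52x^3\ge\rho.$$
Likewise,
$$\begin{aligned}
S_{\hat g}&\ge(1-0.6x+2x^2)(8.6+2.08x-2.44x^2)\\
&=8.6-3.08x+13.512x^2+5.624x^3-4.88x^4\\
&\ge8.6-\frac{3.08^2}{4\cdot13.512}>8.42>4\rho .
\end{aligned}$$

*The range $x\ge0.3$.* The function $\log\Theta$ is convex and vanishes at $0$. By (7), it is nonnegative at $0.3$. So $\Theta\ge1$ on this range. Clearly $p\ge2.1$. Also $q\ge8.6$, because $2.08-2.44x+2.84x^2$ has no real root. Thus (6) holds here too.

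Finally, $r\,dr=4(1+x)^2dx$, so that
$$V=8\pi^2\int_0^\infty e^{-4\psi}r\,dr=32\pi^2\int_0^\infty(1+x)^2e^{-44x/5}dx=4\pi^2\cdot\frac{6065}{5324}.$$
Therefore
$$4\rho\sqrt V=\frac{84\pi}{5}\sqrt{\frac{6065}{5324}}=56.33\ldots$$
This is less than $Y(S^4)$, and Proposition 4 gives the first bound of Theorem 1. The assertion on $\Sigma\times S^2$ follows from the theorem of Akutagawa, Florit and Petean.

### 4.3. Dimension five

Let $m=3$ and $l=2$, and take
$$w=\Big(1+\frac4{21}r^2\Big)^{1/4},\qquad x=w-1,\qquad\psi=\frac72\,x,\qquad\rho=2.$$
Then
$$\psi'=\frac13\,rw^{-3},\qquad\psi''=\frac12w^{-7}-\frac16w^{-3},$$
$$\Delta_0\psi=\frac12\big(w^{-7}+w^{-3}\big),\qquad\psi'^2=\frac7{12}\big(w^{-2}-w^{-6}\big).$$
The hypotheses at infinity hold again. With $\Theta=e^{7x}(1+x)^{-7}\ge1$, formula (5) gives $A=2\Theta$, $B=\Theta p$ and $S_{\hat g}=\Theta q$, where
$$\begin{aligned}
p&=w^7+\tfrac12w^4+\tfrac12-\tfrac74(w^5-w)=2+2x+\tfrac{13}2x^2+\tfrac{39}2x^3+\tfrac{107}4x^4+\tfrac{77}4x^5+7x^6+x^7,\\
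q&=2w^7+4w^4+4-7(w^5-w)=10+2x-4x^2+16x^3+39x^4+35x^5+14x^6+2x^7.
\end{aligned}$$
Clearly $p\ge2$, and $q\ge10$ because $2-4x+16x^2>0$. So (6) holds.

To estimate the volume, we use $\sqrt{w^4-1}\ge2\sqrt x\,(1+\frac34x)$. This gives
$$r^2dr=\frac{21^{3/2}}{4}\sqrt{w^4-1}\;w^3dx\ \ge\ \frac{21^{3/2}}2\sqrt x\,\Big(1+\frac{15}4x+\frac{21}4x^2\Big)dx.$$
Hence
$$V=16\pi^2\int_0^\infty e^{-35x/2}r^2dr\ge4\pi^{5/2}\Big(\frac65\Big)^{3/2}\frac{97}{70}>127.4>6.95^{5/2}.$$
Thus $5\rho V^{2/5}>69.5$. Since $Y(S^5)>69.5$ as well, Proposition 4 gives the second bound. This completes the proof of Theorem 1. ∎

## 5. The path of model spaces: proof of Theorem 2

Let $m=k+1\in\{2,3\}$ and $l=n-m\ge2$. We use the parameter $t=c^2$ and write $y(t)=Y(\mathbb H^m_c\times S^l)$.

The path ends at a weakly critical point. Indeed, the substitution $\sin\vartheta=\tanh r$ gives
$$\frac{dr^2+\sinh^2r\,g_{S^{m-1}}+g_{S^l}}{\cosh^2r}=d\vartheta^2+\sin^2\vartheta\,g_{S^{m-1}}+\cos^2\vartheta\,g_{S^l}.$$
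So $\mathbb H^m_1\times S^l$ is conformal to an open subset of the round sphere. Together with Aubin's inequality, this gives
$$y(t)\le Y(S^n)=y(1)\qquad\text{for }0\le t\le1.\tag{8}$$
Comparisons with both ends of the path were already used in [ADH3]. The new point is a change of unknown which makes the energy concave in $t$ and the norm convex in $t$.

Identify $\mathbb H_c^m$ with $\mathbb R^m$ by the exponential map, and let $dv_t$ be the volume element of $\mathbb H_c^m\times S^l$. Set
$$\alpha=\frac{m-1}2,\qquad Q_t(r)=\frac{cr}{\sinh cr}=\prod_{i\ge1}\Big(1+\frac{tr^2}{i^2\pi^2}\Big)^{-1}.$$
Then $Q_t^{2\alpha}dv_t=dv_0$. The product formula shows that $\log Q_t(r)$ is convex in $t$. Hence **every positive power of $Q_t(r)$ is convex in $t$**.

The map $f\mapsto u=Q_t^\alpha f$ is a bijection of the space of radial $H^1$ functions with compact support. Let $s=\sinh(cr)/c$, with $s=r$ if $c=0$. Integration by parts gives
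$$\int|\nabla u|^2dv_t=\int\big(|\nabla f|^2+W_tf^2\big)\,dv_0,$$
where
$$W_t=\frac{(s^\alpha)''}{s^\alpha}-\frac{(r^\alpha)''}{r^\alpha}=\alpha^2t+\alpha(\alpha-1)\frac{Q_t^2-1}{r^2}.$$
Since $m\le3$, we have $\alpha(\alpha-1)\le0$. So $W_t(r)$ is concave in $t$.

The scalar curvature of $\mathbb H_c^m\times S^l$ is $l(l-1)-m(m-1)t$. By Proposition 1, $y(t)=\inf_fE_t(f)/N_t(f)$, where
$$\begin{aligned}
E_t(f)&=\int\Big(a_n|\nabla f|^2+\big[a_nW_t+l(l-1)-m(m-1)t\big]f^2\Big)dv_0,\\
N_t(f)&=\|u\|^2_{L^{2^*}(dv_t)}=\big\|Q_t^{2(m-1)/n}f^2\big\|_{L^{n/(n-2)}(dv_0)}.
\end{aligned}$$
For fixed $f$, the function $E_t(f)$ is concave in $t$. By Minkowski's inequality, $N_t(f)$ is convex in $t$.

Now let $0\le t_0<t\le1$, and write $t=(1-\tau)t_0+\tau$. Suppose that $y(t_0)\ge0$. By (8), for every $f$,
$$E_t(f)\ge(1-\tau)E_{t_0}(f)+\tau E_1(f)\ge y(t_0)\big[(1-\tau)N_{t_0}(f)+\tau N_1(f)\big]\ge y(t_0)N_t(f).$$
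Hence $y(t)\ge y(t_0)$.

The scalar curvature of $\mathbb R^m\times S^l$ is positive, so $y(0)\ge0$. Taking $t_0=0$ shows that $y\ge0$ on $[0,1]$. The argument therefore applies to every $t_0$, and $y$ is nondecreasing. ∎

## 6. Yamabe invariants in dimensions four and five

We use two classical facts due to Kobayashi [K]; for the first, see also Schoen [Sc]:
$$\sigma(S^1\times S^3)=\sigma(S^4),\qquad\sigma(M_1\#M_2)\ge\min\{\sigma(M_1),\sigma(M_2)\}\quad\text{if }\sigma(M_1),\sigma(M_2)>0.\tag{9}$$

**Proof of Theorem 3.** By Theorems 1 and 2, $\Lambda_{4,1}>56.3$. The first assertion follows by applying the surgery formula repeatedly.

The two framings of a circle in $S^4$ produce $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. So $\sigma(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)\ge56.3$. The theorem of Gursky and LeBrun gives $\sigma(\mathbb{CP}^2\#\mathbb{CP}^2)<56.2$.

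Consider finally a group presented by $a$ generators and $b$ relations. The connected sum of $a$ copies of $S^1\times S^3$ has Yamabe invariant $\sigma(S^4)$, by (9). Surgery on $b$ disjoint circles representing the relations produces a manifold with the given fundamental group and with $\sigma\ge56.3$. ∎

**Proof of Theorem 4.** By (9) and Theorem 3, $\sigma(Z)\ge56.3$. Hence (9) gives $\sigma(\mathbb{CP}^2\#Z)\ge12\sqrt2\,\pi$.

The manifold $Z$ is orientable, so it has a spin$^c$ structure. The first Chern class of this structure is torsion, because $b_2(Z)=0$. Take its connected sum with the canonical spin$^c$ structure of $\mathbb{CP}^2$. We obtain a spin$^c$ structure with $c_1^2=9$ on a positive definite manifold with $b_2=1$. The theorem of Gursky and LeBrun gives $\sigma(\mathbb{CP}^2\#Z)\le4\pi\sqrt{18}=12\sqrt2\,\pi$.

For the last assertion, perform the construction of the preceding proof with $a=b$. The resulting manifold $Z$ has Euler characteristic $2-2a+2b=2$. If the abelianization is finite, then $b_1(Z)=b_3(Z)=0$, and so $b_2(Z)=0$. ∎

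**Proof of Theorem 5.** Let $M$ be a closed simply connected spin five-manifold. The spin bordism group vanishes in dimension five, so $M$ bounds a spin six-manifold. Surgeries in the interior make this six-manifold 2-connected.

By Smale's theorem [Sm], a compact 2-connected six-manifold with nonempty simply connected boundary is a ball with 3-handles attached. Thus $M$ is obtained from $S^5$ by surgeries on two-spheres. The surgery formula and Theorems 1 and 2 give $\sigma(M)\ge\Lambda_{5,2}>69.5$. ∎

## 7. Ending remarks and further questions

We have not determined $\sigma(S^2\times S^2)$. The constants in Theorem 1 are not claimed to be sharp, since the functions $\psi$ were chosen so that (6) can be checked by hand.

The expected value of $Y(\mathbb R^2\times S^2)$ is the one obtained from functions independent of $S^2$, about $59.4$ [AFP]. By Theorem 2, a proof of this symmetry would now also determine $\Lambda_{4,1}$.

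The restriction $k\le2$ in Theorem 2 enters only through the sign of $\alpha(\alpha-1)$. For $k\ge3$ the potential $W_t$ is convex in $t$, and our argument does not decide the conjecture of Ammann, Dahl and Humbert.
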